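\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\ral}{\mathcal R_\alpha}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}
\title[2D Boussinesq equations on the half-plane]{A sharp regularity threshold for the 2D Boussinesq equations with fractional dissipation on the half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

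\begin{abstract}
This paper studies the unforced two-dimensional Boussinesq equations with viscosity $\La^\al u$ and thermal diffusion $\La^\beta\theta$ above a free-slip, insulating wall. For all $\al<1$ sufficiently close to $1$ and all $0<\beta<1$, we prove that global regularity holds if and only if $\al+\beta\ge1$. When $\al+\beta<1$, a fluid at rest with smooth, compactly supported temperature can blow up in finite time. The temperature then carries a jump discontinuity at a moving point of the wall for a whole interval of time. The data that blow up contain an open and dense set in the topology of $C^\al\times L^\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the exact amount of dissipation that prevents singularities in the two-dimensional (2D) Boussinesq equations
\begin{equation}\label{BQE}
\begin{cases}
\pp_t u+u\cdot\na u+\nu\La^\al u=-\na p+\theta\mathbf e_2, & x\in\R^2_+,\ t>0,\\
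\na\cdot u=0, & x\in\R^2_+,\ t>0,\\
\pp_t\theta+u\cdot\na\theta+\kappa\La^\beta\theta=0, & x\in\R^2_+,\ t>0,\\
u(x,0)=u_0(x),\quad \theta(x,0)=\theta_0(x), & x\in\R^2_+ .
\end{cases}
\end{equation}
Here $\R^2_+=\{x_2>0\}$, the unknowns $u$, $p$, $\theta$ are the velocity, pressure and temperature, and $\nu,\kappa>0$, $0<\al,\beta<1$. The wall $x_2=0$ is impermeable, free-slip and insulating. This means that $\La^\al$ and $\La^\beta$ are the powers $\al/2$ and $\beta/2$ of the free-slip Stokes operator and of the Neumann Laplacian. Equivalently, we extend $u_1,p,\theta$ evenly and $u_2$ oddly in $x_2$, and solve \eqref{BQE} on $\R^2$ with $\La=\sqrt{-\De}$ and with the buoyancy replaced by
\[
\sigma\theta\,\mathbf e_2,\qquad \sigma(x)=\sgn x_2 .
\]
Functions are always identified with these extensions.

The Boussinesq equations describe flows driven by differences in temperature. One of the most familiar is the gravity current, in which cold fluid slides along the ground underneath warm fluid \cite{Ben}. The singularity found in this paper forms at the nose of such a current.

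The regularity theory of \eqref{BQE} has been developed mostly on the whole plane, and it is organized around the line $\al+\beta=1$. We recall what is known on each side of this line and on the line itself. In the subcritical case $\al+\beta>1$, global regularity holds for $\al>\frac23$ and in part of the remaining range \cite{CV,MX,SWXY,SWXY2}. In the critical case $\al+\beta=1$, the two endpoints were settled by Hmidi, Keraani and Rousset \cite{HKR1,HKR2}. Jiu, Miao, Wu and Zhang \cite{JMWZ} treated $\al>0.9132\ldots$ and Stefanov and Wu \cite{SW} treated $\al>0.7981\ldots$. After further improvements \cite{WXXY,HS,SWXY}, Li, Wu, Xu and Ye \cite{LWXY} have reached $\al>(\sqrt{57}-5)/4$.

None of these results shows that the line is a true threshold. In the supercritical case $\al+\beta<1$, eventual regularity \cite{JWY} is known for $\al$ near $1$; see also \cite{CX} for norm inflation in supercritical spaces. Singularities have been constructed for the inviscid equations, for instance near a corner \cite{EJ}, at a wall \cite{CH}, and with an external force \cite{CLM}. Related constructions concern the forced hypodissipative Navier--Stokes equations \cite{CMZ} and the inviscid porous medium equation \cite{Dai,Zheng}. To our knowledge, the literature contains no blow-up result for the unforced system that reaches the critical line with both dissipative terms present. Such a sharp dichotomy is known for the one-dimensional fractional Burgers equation \cite{ADV,KNS}.

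This paper proves the dichotomy for \eqref{BQE} along a segment of the critical line. Let $\cY$ be the space of pairs $(u,\theta)$ with the above parities such that
\[
u\in H^1\cap C^{1,\frac12}(\R^2),\qquad \na\cdot u=0,\qquad \theta\in H^1\cap W^{1,\infty}(\R^2).
\]
A solution on $[0,T)$ is called \emph{regular} if it is continuous in $L^2$ and bounded in $\cY$ on compact subintervals. A class of finite smoothness is natural, since the source $\sigma\pp_1\theta$ of the extended vorticity jumps across the wall. Every datum in $\cY$ has a unique maximal regular solution (Lemma \ref{le:local}), whose lifespan is denoted by $T^*$.

\begin{thm}\label{main}
There is an absolute constant $\al_0\in(\frac45,1)$ such that the following holds for all $\al_0<\al<1$, $0<\beta<1$ and $\nu,\kappa>0$.
\begin{enumerate}
\item[(i)] If $\al+\beta\ge1$, then $T^*=\infty$ for all $(u_0,\theta_0)\in\cY$.
\item[(ii)] If $\al+\beta<1$, then $T^*<\infty$ for some data with $u_0=0$ and $\theta_0\in C_c^\infty(\R^2)$. Moreover, for every $\tau>0$, the data with $T^*<\tau$ contain a subset of $\cY$ which is open and dense for the norm $\|u_0\|_{C^\al}+\|\theta_0\|_{L^\infty}$. Whenever $T^*<\infty$,
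\begin{equation}\label{holderblow}
\sup_{t<T^*}\|\theta(t)\|_{C^s}=\infty\qquad\text{for every } s>1-\al-\beta .
\end{equation}
\end{enumerate}
\end{thm}

Part (i) is proved for all $\al>\frac45$, by adapting the whole-plane theory. The main contribution is part (ii). It follows from a more precise statement: every sufficiently steep front that meets the wall at a right angle turns into a shock. Replacing $(u,\theta)$ by $(\nu^{-1}u,\nu^{-2}\theta)(x,t/\nu)$, we take $\nu=1$ from now on. We write
\[
\ep=1-\al,\qquad n(x)=\min\{|x|,1\},
\]
and $[\,\cdot\,]_\ga$ for the H\"older seminorm of order $\ga$. A \emph{front profile} is a function $F:\R\to[-1,1]$ with $F(s)=\sgn s$ for $|s|\ge1$.

\begin{thm}\label{shock}
Let $\al_0<\al<1$, $0<\beta<1-\al$, $\kappa>0$ and $M\ge1$. There are $\delta_0,A_0>0$, depending only on these parameters, with the following property. Let $(u_0,\theta_0)\in\cY$ satisfy $[u_0]_\al+\|\theta_0\|_{L^\infty}\le M$ and
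\begin{equation}\label{data}
|\theta_0(x)-m-aF(x_1/h)|\le a\,(\delta_0+Mn(x)),\qquad x\in\R^2,
\end{equation}
for a front profile $F$ and numbers $m\in\R$, $0<a\le1$, $h>0$. Assume that
\[
T_1:=A_0\,h^{\ep}/a\ \le\ T_2:=\delta_0\,a^{\beta/(\ep-\beta)} .
\]
Then $T^*\le T_1$. The regular solution extends to a global weak solution of finite energy, and there is a Lipschitz curve $X:[0,T_2]\to\{x_2=0\}$ such that, for every $T\in[T_1,T_2]$,
\begin{equation}\label{jump}
\pm\big(\theta(X(T)+x,T)-m\big)\ge\frac a2\qquad\text{for a.e. $x$ with } \pm x_1>|x_2|,\ \ |x|<\frac1{16M}.
\end{equation}
\end{thm}

No symmetry in $x_1$ is assumed. The condition $T_1\le T_2$ says that $a$ is at least a fixed multiple of $h^{1-\al-\beta}$. Hence there are data that blow up and are arbitrarily small in $C^s$, for any $s<1-\al-\beta$. The method has two limitations. It uses the wall in an essential way, so it does not decide the supercritical problem on the whole plane. It also needs $\ep$ to be small, and we have not computed $\al_0$.

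We now explain the main ideas. Let $\om=\pp_1u_2-\pp_2u_1$ and $\na^\perp=(-\pp_2,\pp_1)$. Following \cite{HKR1,MX,JMWZ,SW}, we introduce
\[
G=\om-\ral(\sigma\theta),\qquad \ral=\La^{-\al}\pp_1,
\]
and split the velocity as
\begin{equation}\label{split}
u=\na^\perp\De^{-1}G+\na^\perp\De^{-1}\ral(\sigma\theta)\equiv u_G+u_\theta .
\end{equation}
The field $u_G$ remains Lipschitz even in the supercritical case. Any singularity must therefore come from
\begin{equation}\label{kernel}
u_\theta=c_\al K*(\sigma\theta),\qquad
K(x)=\na^\perp\frac{x_1}{|x|^{1+\ep}}=\frac{\big((1+\ep)x_1x_2,\ x_2^2-\ep x_1^2\big)}{|x|^{3+\ep}},
\end{equation}
where $c_\al>0$ is such that $\al c_\al|x|^{\al-2}$ is the kernel of $\La^{-\al}$. In the frame of a particle on the wall this field is described by the operator
\[
\cV[f](x)=\int_{\R^2}\big(K(y-x)-K(y)\big)\sigma(y)f(y)\,dy,
\]
which is defined for all bounded $f$. The heart of the paper is the following proposition.

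\begin{prop}\label{prop:front}
There is an absolute constant $\ep_0\in(0,\frac1{10})$ such that, for $0<\beta<\ep<\ep_0$ and $M\ge1$, there is $\delta\in(0,\frac14)$ with the following property. Let $0<T'<T\le\delta^3$ and set
\[
\vp=\ep^{1/3},\qquad \ell(t)=\big(\ep(T-t)\big)^{1/\ep},\qquad
\Gamma(t)=\{x:\ |x_1|\le\vp(|x_2|+\ell(t))\}.
\]
Let $\vt$ be Lipschitz on $\R^2\times[0,T']$ and even in $x_2$, with $|\vt|\le3M$ and
\[
\pp_t\vt+V\cdot\na\vt+k_1\La^\beta\vt+k_2\La^{1/2}\vt=0,\qquad k_1,k_2\ge0 .
\]
Here $V$ is bounded, Lipschitz in $x$ and divergence free, with $V_1$ even and $V_2$ odd in $x_2$. Assume that
\begin{equation}\label{hyp}
|V-\cV[\vt]|\le L(t)|x|,\qquad \int_0^{T'}\big(L+k_1\ell^{-\beta}+k_2\ell^{-1/2}\big)\,dt\le\delta^2,
\end{equation}
and that $|\vt(x,0)-F(x_1/h)|\le\delta^2+Mn(x)$ for a front profile $F$ and some $0<h\le\vp\ell(0)/50$. Then
\[
|\vt(x,t)-\sgn x_1|\le\delta+4Mn(x)\qquad\text{for } x\notin\Gamma(t),\quad 0\le t\le T'.
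\]
\end{prop}

The term $k_2\La^{1/2}\vt$ is used only to construct the weak solution. The proposition says that two wedges, one of warm and one of cold fluid, meet at time $T$. Its mechanism is as follows. At distance $r$ from the foot of the front, the velocity is a pure strain $\Sigma(r,t)(-x_1,x_2)$ up to an error $O(r^\al)$. Gravity tilts the front. A tilted front creates positive strain, and this strain turns the front back towards the vertical. We have almost no information on $\vt$ inside $\Gamma(t)$, so the sign of $\Sigma$ cannot be read off from the kernel. Instead we differentiate the strain in time. To leading order the unknown part of $\vt$ enters as an exact square, and we arrive at a Riccati inequality, roughly
\[
\pp_t\Sigma\ \ge\ 3\ep^{-1}r^{-2\ep}-\Sigma^2 .
\]
It drives $\Sigma$ up to $\ep^{-1/2}r^{-\ep}$ at each scale reached by the front. This compression dominates every other part of the velocity and closes the gap at the speed $\ell^\al$. Diffusion changes the temperature in the wedges by at most a multiple of $\int_0^T\ell^{-\beta}dt$, which is finite exactly when $\al+\beta<1$.

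Several ingredients have precedents. The extraction of a leading strain from the Biot--Savart law is due to Kiselev and \v Sver\'ak \cite{KS}, and its use together with a small exponent to Elgindi \cite{Elg}. Moving barriers at a wall were used for inviscid generalized SQG equations in \cite{KRYZ,Zla}. Our treatment of diffusion follows Silvestre, Vicol and Zlato\v s \cite{SVZ}, who produced discontinuities with a \emph{prescribed} supercritical drift. The Riccati inequality is what allows the Boussinesq flow to generate such a drift by itself.

Two sections follow. Section \ref{sec:pre} contains the local theory, the bounds for $G$ and the properties of $\cV$. Section \ref{sec:proof} proves Proposition \ref{prop:front} and then the two theorems.

\section{Preliminaries}\label{sec:pre}

In this section $\frac45<\al<1$ and $0<\beta<1$. We allow the slightly more general thermal diffusion
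\[
\cL=\kappa\La^\beta+\kappa'\La^{1/2},\qquad 0\le\kappa'\le1,
\]
in place of $\kappa\La^\beta$. Throughout the paper, $C$ and $O(\cdot)$ refer to absolute constants, independent of $\ep$ in particular. The letters $A$ and $c$ denote positive constants that may depend on the parameters, and on the data where this is stated.

\subsection{Littlewood--Paley theory}
Let $\De_j$, $j\in\mathbb Z$, be the homogeneous dyadic blocks, and let $B^s_{p,q}$ be the inhomogeneous Besov spaces \cite{BCD}. For bounded $f$ and $0<\ga<1$, the seminorm $[f]_\ga$ is equivalent to $\sup_j2^{j\ga}\|\De_jf\|_{L^\infty}$. We set $[f]_0=\|f\|_{L^\infty}$ and $[f]_1=\|\na f\|_{L^\infty}$. The singular integral formula for $\La^\ga$, $0<\ga<1$, gives
\begin{equation}\label{interp}
\|\La^\ga f\|_{L^\infty}\le A\|f\|_{L^\infty}^{1-\ga}\|\na f\|_{L^\infty}^\ga,\qquad
\|\La^\ga f\|_{L^1}\le A\|f\|_{L^1}^{1-\ga}|f|_{BV}^\ga .
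\end{equation}

We recall that $\|e^{-t\La^\ga}\De_jf\|_{L^p}\le e^{-c2^{j\ga}t}\|\De_jf\|_{L^p}$ for $0<\ga<2$ and $1\le p\le\infty$ \cite{Li}. Differentiation at $t=0$ gives the coercivity of $\La^\ga$ on a block, both in $L^p$ and at a point of maximal modulus; see also \cite{WZ}. Consequently, let $f(t)$ be the $j$-th block of an $L^2$ function, and let $\pp_tf+u\cdot\na f+\La^\ga f=H$ with $u$ Lipschitz and divergence free. Then, for $p\in\{4,\infty\}$,
\begin{equation}\label{duh}
\|f(t)\|_{L^p}\le e^{-c2^{j\ga}t}\|f(0)\|_{L^p}+\int_0^te^{-c2^{j\ga}(t-\tau)}\|H(\tau)\|_{L^p}\,d\tau .
\end{equation}
The same holds for $\cL$, with $2^{j\ga}$ replaced by $d_j=\kappa2^{j\beta}+\kappa'2^{j/2}$.

\subsection{Commutator estimates}
If $\na\cdot u=0$ and $P$ is the convolution with a Schwartz kernel $k$, then
\begin{equation}\label{comm}
[P,u\cdot\na]f(x)=\int\na k(y)\cdot\big(u(x-y)-u(x)\big)f(x-y)\,dy,
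\end{equation}
and the integral does not change if a constant is subtracted from $f$.

\begin{lemma}\label{le:comm}
For $j\in\mathbb Z$, $0<\ga\le1$ and $0\le s\le1$,
\begin{align}
\|[\De_j,u\cdot\na]f\|_{L^\infty}&\le A2^{j(1-\ga-s)}[u]_\ga[f]_s,\label{c1}\\
\|[\De_j\ral,u\cdot\na]f\|_{L^\infty}&\le A2^{j(1+\ep-\ga)}[u]_\ga\|f\|_{L^\infty},\label{c2}\\
\|[\De_j,u\cdot\na]\om\|_{L^\infty}&\le A2^{j(2-2\ga)}[u]_\ga^2,\label{c3}\\
\|\De_j\pp_1(\sigma\theta)\|_{L^\infty}&\le A2^{j(1-s)}[\theta]_s,\label{c4}\\
\|\De_j\ral(\sigma\cL\theta)\|_{L^\infty}&\le A2^{j\ep}d_j\|\theta\|_{L^\infty}.\label{c5}
\end{align}
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{comm}. For \eqref{c3}, fix $x$ and put $v=u-u(x)$. The commutator at $x$ equals $\De_j\,\mathrm{curl}\,\mathrm{div}(v\otimes v)(x)$, and $|v(x-y)|\le[u]_\ga|y|^\ga$. For \eqref{c4}, the kernel of $\De_j\pp_1$ has zero integral on each horizontal line. We may therefore replace $\theta(x-y)$ by $\theta(x-y)-\theta(x_1,x_2-y_2)$ in the convolution. Finally, let $k_j$ be the kernel of $\De_j\ral$. The function $\sigma k_j(x-\cdot)$ has $L^1$ norm at most $A2^{j\ep}$ and total variation at most $A2^{j(1+\ep)}$. Moving $\cL$ onto it and using \eqref{interp} gives \eqref{c5}.
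\end{proof}

We also use the commutator estimates of Stefanov and Wu \cite[Lemma 2.5]{SW}. With $\sigma\theta$ in the role of the temperature, they state that for all $j\in\mathbb Z$
\begin{equation}\label{SWcomm}
\|\De_j[\ral,u\cdot\na](\sigma\theta)\|_{L^4}\le A\big(2^{j\ep}\|G\|_{L^4}+2^{2j\ep}\|\theta\|_{L^4}\big)\|\theta\|_{L^\infty}.
\end{equation}

\subsection{Local solutions and a continuation criterion}
Since $u_2=0$ on the wall, a regular solution satisfies, on all of $\R^2$,
\begin{equation}\label{vort}
(\pp_t+u\cdot\na+\La^\al)\om=\pp_1(\sigma\theta),\qquad
(\pp_t+u\cdot\na)(\sigma\theta)=-\sigma\cL\theta .
\end{equation}
It obeys the usual energy identities, as well as
\[
\inf\theta_0\le\theta\le\sup\theta_0,\qquad \|\theta(t)\|_{L^q}\le\|\theta_0\|_{L^q}\ \ (q\ge2),\qquad
\|u(t)\|_{L^2}\le\|u_0\|_{L^2}+t\|\theta_0\|_{L^2}.
\]
These bounds control the low frequencies on bounded time intervals.

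\begin{lemma}\label{le:local}
Every datum in $\cY$ has a unique maximal regular solution. If $T^*<\infty$, then $\sup_{t<T^*}\|\na u(t)\|_{L^\infty}=\infty$.
\end{lemma}

\begin{proof}
For $q\in\{2,\infty\}$ the transport estimates give
\[
\|\na\theta(t)\|_{L^q}\le\|\na\theta_0\|_{L^q}\,e^{\int_0^t\|\na u\|_{L^\infty}d\tau},\qquad
\|\om(t)\|_{L^q}\le\|\om_0\|_{L^q}+\int_0^t\|\na\theta\|_{L^q}\,d\tau .
\]
By \eqref{duh} and \eqref{c1},
\[
[\om(t)]_{\frac12}\le A[\om_0]_{\frac12}+A\int_0^t\Big(\|\na u\|_{L^\infty}[\om]_{\frac12}+(t-\tau)^{-\frac1{2\al}}\|\na\theta\|_{L^\infty}\Big)d\tau .
\]
Also $\|\na u\|_{L^2\cap C^{1/2}}\le A\|\om\|_{L^2\cap C^{1/2}}$. These estimates close on a time interval that depends only on the norm of the datum in $\cY$. They also bound the solution in $\cY$ as long as $\na u$ is bounded.

Existence follows from the standard iteration in which the transporting velocity is taken from the previous step. The iteration preserves the parities. It adds to the vorticity equation a term bilinear in the gradients of two consecutive velocities, which is harmless because $L^2\cap C^{1/2}$ is an algebra. The iterates are thus bounded in $\cY$ for a short time. Since they are uniformly Lipschitz, the energy estimate for their differences gives convergence in $C_tL^2_x$. The same estimate gives uniqueness.
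\end{proof}

\begin{lemma}\label{le:crit}
Let $\frac12\le\ga<1$. Assume either that $\ga+\beta>1$, or that $\ga>\frac12$ and $\kappa'>0$. If $T^*<\infty$, then $\sup_{t<T^*}[u(t)]_\ga=\infty$.
\end{lemma}

\begin{proof}
Suppose that $[u]_\ga$ is bounded on $[0,T^*)$. Below, all seminorms are suprema over this interval, $j\ge0$, and $A$ may depend on the solution. By assumption $d_j\ge c2^{j(1-\ga+\eta)}$ for some $\eta>0$. Hence \eqref{duh} and \eqref{c1} give
\[
\|\De_j\theta\|_{L^\infty}\le A2^{-j}+A2^{-j(s+\eta)}[\theta]_s .
\]
Starting from $s=0$, we obtain $[\theta]_{1/2}<\infty$ in finitely many steps. Now \eqref{vort}, \eqref{c3} and \eqref{c4} yield, for $0<\ga'<1$,
\[
\|\De_j\om\|_{L^\infty}\le A2^{-j/2}+A2^{-j\al}\big(2^{j(2-2\ga')}[u]_{\ga'}^2+2^{j/2}\big).
\]
For $\ga'=\frac12$ the right side is at most $A2^{j\ep}$, so $[u]_\al<\infty$. For $\ga'=\al$ it is summable in $j$. Thus $\na u$ is bounded, contrary to Lemma \ref{le:local}.
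\end{proof}

\subsection{Bounds for $G$}
The next lemma is a version of the $L^q$ bounds of \cite{JMWZ,SW}. It does not require $\al+\beta\ge1$.

\begin{lemma}\label{le:L4}
For every finite $T\le T^*$, the quantities $\|G\|_{L^4}$ and $[u]_{1/2}$ are bounded on $[0,T)$.
\end{lemma}

\begin{proof}
Here $A$ may depend on the data. By \eqref{vort},
\begin{equation}\label{Geq}
(\pp_t+u\cdot\na+\La^\al)G=f:=[\ral,u\cdot\na](\sigma\theta)-\ral(\sigma\cL\theta).
\end{equation}
Let $Y(t)=1+\sup_{\tau\le t}\|G(\tau)\|_{L^4}$. From \eqref{split} we have $\|u(\cdot-y)-u\|_{L^4}\le A(|y|Y+|y|^\al)$. So \eqref{comm} gives $\|[\De_j,u\cdot\na]\theta\|_{L^4}\le A2^{j\ep}Y$ for $j\ge0$, and by \eqref{duh}
\[
\|\De_j\cL\theta\|_{L^4}\le Ad_j\|\De_j\theta\|_{L^4}\le Ad_j2^{-j}\|\na\theta_0\|_{L^4}+A2^{j\ep}Y\le A2^{j\ep}Y .
\]
Multiplication by $\sigma$ is bounded on $B^s_{4,\infty}$ for $-\frac34<s<\frac14$ \cite[Section 2.8.7]{Tri}. Using this with $s=-\ep$, together with \eqref{SWcomm}, we find $\|f\|_{B^{-2\ep}_{4,\infty}}\le AY$.

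Put $H=|G|G$ and $\mathcal D=\|\La^{\al/2}H\|_{L^2}$. The Stroock--Varopoulos inequality gives $\int G^3\La^\al G\,dx\ge c\mathcal D^2$. Since $G^3=|H|^{1/2}H$, H\"older's inequality gives
\[
\|G^3(\cdot-y)-G^3\|_{L^{4/3}}\le C\|G\|_{L^4}\|H(\cdot-y)-H\|_{L^2}\le AY\mathcal D|y|^{\al/2}.
\]
The condition $\al>\frac45$ means that $2\ep<\frac\al2$, so $\|G^3\|_{B^{2\ep}_{4/3,1}}\le A(Y^3+Y\mathcal D)$. Testing \eqref{Geq} with $G^3$, we obtain
\[
\frac14\frac d{dt}\|G\|_{L^4}^4+c\mathcal D^2\le AY^4+AY^2\mathcal D\le AY^4+c\mathcal D^2 .
\]
Gronwall's inequality bounds $Y$. Finally, $[u_G]_{1/2}\le A\|G\|_{L^4}$ and $\|u_\theta\|_{C^\al}\le A\|\theta\|_{L^2\cap L^\infty}$.
\end{proof}

\begin{lemma}\label{le:lip}
Let $\beta\le\frac12$.
\begin{enumerate}
\item[(a)] For every finite $T\le T^*$, the quantities $[u]_\al$ and $\|\na u_G\|_{L^\infty}$ are bounded on $[0,T)$.
\item[(b)] Let $[u_0]_\al+\|\theta_0\|_{L^\infty}\le M$ with $M\ge1$. There are $t_0,A>0$, depending only on $\al,\beta,\kappa,M$, such that
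\[
[u(t)]_\al\le A,\qquad \|\na u_G(t)\|_{L^\infty}\le At^{-\ep/\al}\qquad\text{for } 0<t<\min\{t_0,T^*\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{vort}, the block $G_j=\De_jG$ satisfies
\[
(\pp_t+u\cdot\na+\La^\al)G_j=-[\De_j,u\cdot\na]\om+[\De_j\ral,u\cdot\na](\sigma\theta)-\De_j\ral(\sigma\cL\theta).
\]
Let $Z_\ga(t)=1+\|\theta_0\|_{L^\infty}+\sup_{\tau\le t}[u(\tau)]_\ga$. Lemma \ref{le:comm} and \eqref{duh} give, for $j\in\mathbb Z$,
\begin{multline}\label{Gj}
\|G_j(t)\|_{L^\infty}\le e^{-c2^{j\al}t}\|G_j(0)\|_{L^\infty}\\
+A\min\{t,2^{-j\al}\}\big(2^{j(2-2\ga)}+2^{j(1+\ep-\ga)}+2^{j\ep}d_j\big)Z_\ga(t)^2 .
\end{multline}

For (a), let $A$ depend on the data and on $T$. For $j\ge0$ we have $\|G_j(0)\|_{L^\infty}\le A2^{-j/2}$, by \eqref{c4}. Taking $\ga=\frac12$ and using Lemma \ref{le:L4}, we get $\|G_j\|_{L^\infty}\le A2^{j\ep}$, so $[u]_\al$ is bounded. Taking $\ga=\al$, we then get $\|G_j\|_{L^\infty}\le A2^{j(2\ep-1/2)}$, which is summable over $j\ge0$. For $j<0$ we use $\|G_j\|_{L^\infty}\le A2^{j/2}\|G\|_{L^4}$. Since $\|\na u_G\|_{L^\infty}\le A\sum_j\|G_j\|_{L^\infty}$, this proves (a).

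For (b), take $\ga=\al$ and $t\le1$. We have
\[
\|G_j(0)\|_{L^\infty}\le A2^{j\ep},\qquad [u]_\al\le A+A\sup_j2^{-j\ep}\|G_j\|_{L^\infty}.
\]
Moreover $2^{jb}\min\{t,2^{-j\al}\}\le t^{1-b/\al}$ for $0\le b\le\al$. Thus \eqref{Gj} implies
\[
Z_\al(t)\le A+At^{1-\frac1{2\al}}Z_\al(t)^2 .
\]
As $Z_\al$ is continuous, it is bounded by $2A$ up to a time $t_0$ depending only on $A$. We now sum \eqref{Gj} over $j$. The first term contributes at most $At^{-\ep/\al}$. The second contributes at most $A$, because $2\ep$, $\ep+\beta$ and $\ep+\frac12$ lie in $(0,\al)$.
\end{proof}

\subsection{The velocity near a point of the wall}
Define
\[
W(y)=\sigma(y)\pp_1K_1(y)=(1+\ep)\frac{|y_2|\big(y_2^2-(2+\ep)y_1^2\big)}{|y|^{5+\ep}},\qquad
\Sigma_f(r)=\int_{|y|>r}Wf\,dy .
\]
The function $W$ is even in each variable and homogeneous of degree $-2-\ep$. It satisfies
\begin{equation}\label{W}
|W|+|y||\na W|\le C|y|^{-2-\ep},\qquad |\pp_1W|\le C|y_1||y|^{-4-\ep},\qquad W(0,y_2)\ge|y_2|^{-2-\ep}.
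\end{equation}

\begin{lemma}\label{le:V}
Let $f$ be even in $y_2$, with $|f|\le1$. Then $\cV[f]$ is continuous and divergence free, and the following hold.
\begin{enumerate}
\item[(a)] $|\cV[f](x)-\Sigma_f(r)(-x_1,x_2)|\le Cr^\al$ for $|x|\le r$. In particular, $|\cV[f](x)|\le C\ep^{-1}|x|^\al$.
\item[(b)] If $|f|\le n$, then $|\cV[f](x)|\le C\ep^{-1}|x|$.
\item[(c)] If $f$ is supported in $\{|y_1|\le\vp(|y_2|+\ell)\}$, where $0<\vp\le1$, then $|\cV_1[f](0,x_2)|\le C\vp^{\al/2}|x_2|^\al$ for $|x_2|\ge\ell$.
\item[(d)] $\cV[1]=0$, and $\cV_1[\sgn y_1](0,x_2)=-\frac4\al|x_2|^\al$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows by truncating $f$ to large balls, since the integrals converge locally uniformly in $x$.

For (a), the region $|y|\le2r$ contributes $O(r^\al)$, because $|K(y)|\le C|y|^{\al-2}$. For $|y|>2r$,
\begin{equation}\label{taylor}
K(y-x)-K(y)=-x\cdot\na K(y)+O(r^2|y|^{-3-\ep}),
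\end{equation}
and the remainder again contributes $O(r^\al)$. The functions $\pp_2K_1$ and $\pp_1K_2$ are even in $y_2$, while $\sigma f$ is odd, so they contribute nothing. Since $\pp_2K_2=-\pp_1K_1$, the linear term gives exactly $\Sigma_f(2r)(-x_1,x_2)$. It remains to note that $|\Sigma_f(2r)-\Sigma_f(r)|\le Cr^{-\ep}$ and $|\Sigma_f(r)|\le C\ep^{-1}r^{-\ep}$.

For (b), we may assume $|x|\le1$, by (a). The region $|y|\le2|x|$ contributes $O(|x|^{1+\al})$. The rest contributes at most $C|x|\int n(y)|y|^{-2-\ep}dy\le C\ep^{-1}|x|$.

For (c), let $r=|x_2|$. The part of the support in $\{|y|\le2r\}$ has area at most $C\vp r^2$. The integral of $|y-x|^{\al-2}$ or of $|y|^{\al-2}$ over a set of this area is at most $C\vp^{\al/2}r^\al$. For $|y|>2r$ we use \eqref{taylor}. The linear term has zero first component because $x_1=0$. The remainder contributes $O(\vp r^\al)$, since $|y_1|\le2\vp|y|$ on this part of the support.

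For (d), we integrate first in $y_1$. For $b\ne0$,
\[
\int_\R K(y_1,b)\,dy_1=0,\qquad \int_\R K_1(y_1,b)\sgn y_1\,dy_1=2|b|^{-\ep}\sgn b .
\]
The first identity gives $\cV[1]=0$. Put $P(y_2)=\frac2\al(|y_2-x_2|^\al-|y_2|^\al)$, which vanishes at $\pm\infty$. The second identity gives
\[
\cV_1[\sgn y_1](0,x_2)=\int_\R P'(y_2)\sgn y_2\,dy_2=-2P(0)=-\frac4\al|x_2|^\al . \qedhere
\]
\end{proof}

\section{On the collapse of a front}\label{sec:proof}

We first prove Proposition \ref{prop:front}. The two theorems then follow by combining it with Section \ref{sec:pre}.

\begin{proof}[Proof of Proposition \ref{prop:front}]
The parameters are chosen in the following order. First $\ep_0$ is taken small, depending only on absolute constants. The constants $A$ depend on $\ep,\beta,M$, but not on $\delta$. Then $\delta$ is taken so small that $A\delta\le\frac14$ for each of the finitely many $A$ below. Set
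\begin{gather*}
N=\ep^{-1/2},\qquad r_0=\delta^{1/\ep},\\
\lambda(t)=\delta^{-1}+L+k_1\ell^{-\beta}+k_2\ell^{-1/2},\qquad J(t)=\frac1{4\delta}\int_0^t\lambda(t')\,dt' .
\end{gather*}
By \eqref{hyp} and $T\le\delta^3$,
\begin{equation}\label{J}
0\le J\le\delta/2,\qquad J'\ge A\lambda,\qquad \ell(0)\le r_0/2,\qquad \ell'=-\ell^\al .
\end{equation}
Let $E(t)$ be the larger of the two numbers
\[
\sup_{x\in\R^2}\big(|\vt|-1-4Mn\big),\qquad \sup_{x\notin\Gamma(t)}\big(|\vt-\sgn x_1|-4Mn\big).
\]
The function $E$ is continuous, because $\vt$ is Lipschitz and the complement of $\Gamma(t)$ consists of two wedges that move by translation. Also $E(0)\le\delta^2$. It therefore suffices to assume that $E\le2\delta$ on an interval $[0,t_1]\subset[0,T']$ and to deduce that $E\le\delta$ there. All times below lie in $[0,t_1]$.

\medskip
\noindent{\bf Step 1. Decomposition.}
Let $\vt^\flat$ equal $\sgn x_1$ outside $\Gamma(t)$, and the truncation of $\vt$ to $[-1,1]$ inside. Then
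\[
\vt=\vt^\flat+e,\qquad \vt^\flat=\sgn x_1+g,\qquad |e|\le2\delta+4Mn,
\]
where $|g|\le2$ and $g$ is supported in $\Gamma(t)$. Put $V^\flat=\cV[\vt^\flat]$. Parts (a) and (b) of Lemma \ref{le:V} and \eqref{hyp} give
\begin{equation}\label{rem}
|V^\flat|\le A|x|^\al,\qquad |V-V^\flat|+|\vt V-\vt^\flat V^\flat|\le A\delta|x|^\al+A\lambda|x| .
\end{equation}
Here we also used $n(x)|x|^\al\le|x|$. Since $W$ is even in $y_1$, the strain of $V^\flat$ is
\[
\Sigma(r,t):=\Sigma_{\vt^\flat}(r)=\int_{|y|>r}Wg\,dy .
\]
On $\Gamma(t)\cap\{|y|\ge\ell(t)\}$ we have $|y_1|\le2\vp|y|$. This set meets each circle about the origin in arcs of total angle at most $C\vp$. In particular,
\begin{equation}\label{triv}
|\Sigma(r,t)|\le C\vp\ep^{-1}r^{-\ep},\qquad |\Sigma(r,t)-\Sigma(2r,t)|\le C\vp r^{-\ep}\qquad\text{for } r\ge\ell(t).
\end{equation}

To differentiate in time we use a smoothed version of $\Sigma$. Fix a smooth $\zeta$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
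\[
W_r(y)=W(y)\zeta(|y|/r),\qquad Q(r,t)=r^\ep\int\vt\,W_r\,dy .
\]
For $r\le r_0$ we have $r^\ep|\int eW_r\,dy|\le A(\delta+r^\ep)\le A\delta$. Hence
\begin{equation}\label{QS}
|Q(r,t)-r^\ep\Sigma(r,t)|\le C\vp+A\delta\le1\qquad\text{for } \ell(t)\le r\le r_0 .
\end{equation}

\medskip
\noindent{\bf Step 2. The Riccati inequality.}
Let $\ell(t)\le r\le r_0$. By \eqref{W} and \eqref{interp}, we have $|\na W_r|\le C|y|^{-3-\ep}\mathbf 1_{|y|>r}$ and $\|\La^\ga W_r\|_{L^1}\le Ar^{-\ep-\ga}$ for $\ga\in\{\beta,\frac12\}$. Testing the equation with $W_r$ and using \eqref{rem}, we obtain for a.e.\ $t$
\begin{equation}\label{dQ}
\pp_tQ\ge r^\ep(I_1+I_2)-A\delta r^{-\ep}-A\lambda,
\end{equation}
where
\[
I_1=\int\sgn y_1\,V^\flat\cdot\na W_r\,dy,\qquad I_2=\int g\,V^\flat\cdot\na W_r\,dy .
\]

Since $V^\flat$ is divergence free and $|V^\flat W_r|\le A|y|^{-1-2\ep}$, integration by parts gives
\[
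I_1=-2\int_\R V^\flat_1(0,y_2)W_r(0,y_2)\,dy_2 .
\]
For $|y_2|\ge\ell$, parts (c) and (d) of Lemma \ref{le:V} show that
\[
V_1^\flat(0,y_2)\le\big(-4+C\vp^{\al/2}\big)|y_2|^\al\le-2|y_2|^\al .
\]
Together with \eqref{W}, this yields
\begin{equation}\label{I1}
I_1\ge8\int_{2r}^\infty y_2^{-1-2\ep}\,dy_2=\frac4\ep(2r)^{-2\ep}\ge3N^2r^{-2\ep}.
\end{equation}

In $I_2$ we insert the expansion of Lemma \ref{le:V}(a),
\[
V^\flat(y)=\Sigma(|y|)(-y_1,y_2)+O(|y|^\al).
\]
The error contributes at most $C\vp\int_r^\infty\rho^{-1-2\ep}d\rho\le C\vp\ep^{-1}r^{-2\ep}$. By homogeneity,
\[
(-y_1,y_2)\cdot\na W=-(2+\ep)W-2y_1\pp_1W .
\]
In view of \eqref{W}, on the support of $g$ and for $|y|>r$ we thus have
\[
\big|(-y_1,y_2)\cdot\na W_r+(2+\ep)W\big|\le C\big(\vp^2+\mathbf 1_{|y|<2r}\big)|y|^{-2-\ep}.
\]
By \eqref{triv}, the contribution of this error to $I_2$ is at most
\[
C\vp\cdot\vp\ep^{-1}\big(\vp^2\ep^{-1}+1\big)r^{-2\ep}\le C\vp\ep^{-1}r^{-2\ep},
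\]
where we used $\vp^3=\ep$. The term that remains is an exact square. Indeed, $\pp_\rho\Sigma(\rho)=-\int_{|y|=\rho}Wg$ for a.e.\ $\rho$, and so
\[
\int_{|y|>r}\Sigma(|y|)\,Wg\,dy=-\int_r^\infty\Sigma\,\pp_\rho\Sigma\,d\rho=\frac12\Sigma(r)^2 .
\]
We conclude that
\begin{equation}\label{I2}
I_2\ge-\Big(1+\frac\ep2\Big)\Sigma(r)^2-C\vp N^2r^{-2\ep}.
\end{equation}

If $|Q|\le N$, then $|r^\ep\Sigma|\le N+1$ by \eqref{QS}. For small $\ep_0$,
\[
3N^2-\Big(1+\frac\ep2\Big)(N+1)^2-C\vp N^2-1\ge N^2 .
\]
Hence \eqref{dQ}, \eqref{I1}, \eqref{I2} and \eqref{J} give
\begin{equation}\label{ric}
\pp_tQ\ge N^2r^{-\ep}-J'\qquad\text{whenever } \ell(t)\le r\le r_0 \text{ and } |Q(r,t)|\le N .
\end{equation}

\medskip
\noindent{\bf Step 3. A lower bound for the strain at all scales.}
We claim that
\begin{equation}\label{lower}
r^\ep\Sigma(r,t)\ge\min\{N^2r^{-\ep}t,\,N\}-3\qquad\text{for } 2\ell(t)\le r\le r_0 .
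\end{equation}
We first integrate \eqref{ric}. If $\ell(t')\le r\le r_0$ and $Q(r,t')\ge q\ge-5$, then
\begin{equation}\label{ode}
Q(r,t)\ge\min\{q+N^2r^{-\ep}(t-t'),\,N\}-1\qquad\text{for } t\ge t'.
\end{equation}
To see this, let $P(t)$ be the minimum in \eqref{ode} minus $J(t)$. Then $-N+1\le P\le N$ and $P(t')\le Q(r,t')$. By \eqref{ric}, the difference $Q-P$ is nondecreasing wherever it lies in $(-1,0)$. Hence it never becomes negative, and \eqref{ode} follows.

Suppose that $\ell(0)\le r\le r_0$. The function $F(y_1/h)-\sgn y_1$ is supported in the strip $|y_1|\le h$, so
\[
|Q(r,0)|\le Ch/r+A\delta\le1 .
\]
By \eqref{ode},
\begin{equation}\label{outer}
Q(r,t)\ge\min\{N^2r^{-\ep}t,\,N\}-2 .
\end{equation}

Now suppose that $r<\ell(0)$. Define $t_r$ by $\ell(t_r)=r$, and note that
\[
t_{r/2}-t_r=\ep^{-1}(1-2^{-\ep})r^\ep\ge r^\ep/2 .
\]
So \eqref{ode} gives the implication
\begin{equation}\label{ind}
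Q(r,t_r)\ge-5\quad\Longrightarrow\quad Q(r,t)\ge N-1\ \text{ for } t\ge t_{r/2}.
\end{equation}
On the other hand, \eqref{triv} and \eqref{QS} give
\[
Q(r,t_r)\ge2^{-\ep}Q(2r,t_r)-3 .
\]
If $2r\ge\ell(0)$, the right side is at least $-5$ by \eqref{outer}. If $2r<\ell(0)$ and $Q(2r,t_{2r})\ge-5$, it is at least $-5$ by \eqref{ind} at the scale $2r$. By induction over dyadic ranges of $r$, the hypothesis of \eqref{ind} holds whenever $t_r\le t_1$. Since $t\ge t_{r/2}$ means $r\ge2\ell(t)$, the claim \eqref{lower} follows from \eqref{outer}, \eqref{ind} and \eqref{QS}.

\medskip
\noindent{\bf Step 4. The fluid flows into the gap.}
Fix a smooth function $\mu$ on $[0,\infty)$ with $0\le\mu'\le1$, $\mu(\tau)=\tau$ for $\tau\le1$, and $\mu'(\tau)=0$ for $\tau\ge2$. Define
\[
z=|x_2|+\ell(t),\qquad \tau=Ntz^{-\ep},\qquad w=\vp z\,e^{\mu(\tau)+J(t)-3},\qquad \xi=\frac{x_1}w .
\]
Then $e^{-3}\vp z\le w\le\vp z$. The factor $e^{\mu(\tau)}$ lets the gap widen during the short time that the strain needs to build up. With $D=\pp_t+V\cdot\na$, we claim that
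\begin{equation}\label{inflow}
D|\xi|\le0\qquad\text{a.e.\ on the set } \tfrac12\le|\xi|\le1 .
\end{equation}
By symmetry we may take $x_2>0$. On this set $|x|\le2z$ and $|x_1|\ge\vp z/50$. A direct computation gives
\begin{equation}\label{Dxi}
D\log|\xi|=\frac{V_1}{x_1}-\varkappa\,\frac{V_2-\ell^\al}z-N\mu'(\tau)z^{-\ep}-J',
\end{equation}
where $\varkappa=1-\ep\tau\mu'(\tau)\in[0,1]$.

If $2z>r_0$, then $z^{-\ep}\le2/\delta\le2\lambda$. By \eqref{rem}, $|V|+\ell^\al\le A\lambda z$, and \eqref{Dxi} is at most $A\lambda-J'\le0$.

If $2z\le r_0$, then Lemma \ref{le:V}(a) with $r=2z$ and \eqref{rem} give
\[
|V-\Sigma(2z)(-x_1,x_2)|\le Cz^\al+A\lambda z .
\]
The terms containing $\lambda$ are absorbed by $J'$, and therefore
\[
z^\ep D\log|\xi|\le-\Big(1+\varkappa\frac{x_2}z\Big)z^\ep\Sigma(2z)+\frac C\vp-N\mu'(\tau).
\]
We apply \eqref{lower} with $r=2z\ge2\ell$. For $\tau\le1$, we have $\mu'=1$ and $z^\ep\Sigma(2z)\ge-3$, so the right side is at most $6+C/\vp-N$. For $\tau\ge1$, we have $z^\ep\Sigma(2z)\ge N/4$, so it is at most $C/\vp-N/4$. Both bounds are negative for small $\ep_0$, because $N\vp=\ep^{-1/6}$. This proves \eqref{inflow}.

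\medskip
\noindent{\bf Step 5. Comparison.}
Let $\eta$ be smooth and nondecreasing, with $\eta=-1$ on $(-\infty,\frac12]$ and $\eta=1$ on $[1,\infty)$. Set
\[
b_-=\eta(\xi)-4Mn-\delta^2-J,\qquad b_+=-\eta(-\xi)+4Mn+\delta^2+J .
\]
By \eqref{inflow}, $D[\eta(\pm\xi)]\le0$, and by \eqref{rem}, $|Dn|\le A\lambda$. Moreover $|b_\pm|\le A$ and $|\na b_\pm|\le A/\ell$. Writing $\cL_0=k_1\La^\beta+k_2\La^{1/2}$, we get $|\cL_0b_\pm|\le A\lambda$ from \eqref{interp}. Since $J'\ge A\lambda$,
\[
(D+\cL_0)b_-\le0\le(D+\cL_0)b_+\qquad\text{a.e.}
\]
At $t=0$ we have $w\ge e^{-3}\vp\ell(0)\ge2h$. Hence $\eta(\xi)\le F(x_1/h)\le-\eta(-\xi)$, and $b_-\le\vt\le b_+$ initially.

The Lipschitz function $f=(b_--\vt)_+$ is supported in the unit ball, because $|\vt|\le3M$. As $V$ is divergence free,
\[
\frac12\frac d{dt}\|f\|_{L^2}^2\le-\int f\,\cL_0(b_--\vt)\,dx\le0 .
\]
The last inequality follows by symmetrizing the singular integral. Thus $b_-\le\vt$ on $[0,t_1]$, and in the same way $\vt\le b_+$. Since $|\eta|\le1$ everywhere and $|\xi|\ge1$ outside $\Gamma(t)$, we obtain $E\le\delta^2+J\le\delta$. The continuity argument is closed, and the proposition is proved.
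\end{proof}

We next apply the proposition to the Boussinesq equations.

\begin{proof}[Proof of Theorem \ref{shock}]
Let $\al_0=1-\ep_0$, and let $\delta$ be given by Proposition \ref{prop:front}. Fix $T\in[T_1,T_2]$. For $0\le\kappa'\le1$, consider the regular solution with diffusion $\cL$ on an interval $[0,T']$ on which it exists, with $T'<T$. Let $X'=u(X,t)$ and $X(0)=0$. This trajectory stays on the wall. In the time variable $\bar t=c_\al at$, define
\[
\vt(x,\bar t)=\frac{\theta(X(t)+x,t)-m}a,\qquad V(x,\bar t)=\frac{u(X(t)+x,t)-u(X(t),t)}{c_\al a}.
\]
We check the hypotheses of Proposition \ref{prop:front}, with final time $\bar T=c_\al aT$. The equation holds with $k_1=\kappa/(c_\al a)$ and $k_2=\kappa'/(c_\al a)$. If $\delta_0\le\delta^2$, the condition on $\vt(\cdot,0)$ follows from \eqref{data}, and $|\vt|\le3M$ by the maximum principle. With $A_0=(50/\vp)^\ep/(\ep c_\al)$, the inequality $T\ge T_1$ is exactly $h\le\vp\ell(0)/50$.

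By \eqref{split}, \eqref{kernel} and $\cV[1]=0$, the first part of \eqref{hyp} holds with $L=\|\na u_G\|_{L^\infty}/(c_\al a)$. We have $T\le\delta_0$, and we take $\delta_0<t_0$. Lemma \ref{le:lip}(b) then gives
\[
\int L\,d\bar t=\int_0^{T'}\|\na u_G\|_{L^\infty}\,dt\le A\delta_0^{1-\ep/\al}.
\]
The supercritical condition $\beta<\ep$ enters in the bound
\[
\int_0^{\bar T}k_1\ell^{-\beta}\,d\bar t=\frac{k_1\,\ell(0)^{\ep-\beta}}{\ep-\beta}\le Aa^{-\beta/\ep}\,T^{1-\beta/\ep}\le A\delta_0^{1-\beta/\ep}.
\]
Choose $\delta_0$ so small that both bounds are at most $\delta^2/3$, and that $\bar T\le\delta^3$. For fixed $T'<T$, the term containing $k_2$ in \eqref{hyp} is also at most $\delta^2/3$ if $\kappa'$ is zero or sufficiently small. For such $\kappa'$ and for $t\le T'$, the proposition gives
\begin{equation}\label{wedge}
\pm\big(\theta(X(t)+x,t)-m\big)\ge\frac a2\quad\text{if } \pm x_1>|x_2|+\ell(c_\al at),\ \ |x|<\frac1{16M}.
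\end{equation}

Take $\kappa'=0$ and $T=T_1$. If $T^*>T_1$, then \eqref{wedge} holds for all $t<T_1$. Since $\ell(c_\al at)\to0$ as $t\to T_1$, this contradicts the Lipschitz bound for $\theta$ on $[0,T_1]$. Hence $T^*\le T_1$.

For $\kappa'>0$ the solution is global, by Lemma \ref{le:lip}(a) and Lemma \ref{le:crit}. On bounded time intervals, and uniformly in $\kappa'$, the pair $(u,\theta)$ is bounded in $L^\infty_tL^2_x$ and in $L^2_t(H^{\al/2}\times H^{\beta/2})$. Its time derivative is bounded in $L^\infty_tH^{-3}$. Along a sequence $\kappa'\to0$, the solutions therefore converge strongly in $L^2_{\rm loc}$, and weakly in $L^2$ at each time. The limit is a weakly continuous distributional solution of \eqref{BQE} with the same energy bounds. On compact subintervals of $[0,T^*)$, the energy estimate for the difference with the regular solution bounds this difference by a multiple of $\kappa'$. So the limit extends the regular solution.

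By Lemma \ref{le:lip}(b) and the energy bound, the velocities are uniformly bounded on $[0,T_2]$. Along a subsequence the trajectories converge uniformly to a Lipschitz curve $X$. For each $T\in[T_1,T_2]$ and each $t<T$, the inequality \eqref{wedge} passes to the weak limit for a.e.\ $x$. Letting $t\to T$ and using weak continuity, we obtain \eqref{jump}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\kappa'=0$. We begin with an observation, valid for $\beta\le\ep$. Suppose that $T^*<\infty$ and that $[\theta]_s$ is bounded on $[0,T^*)$ for some $s>\ep-\beta$. We may assume $s<\ep$. By \eqref{c4}, $[u_\theta]_{\al+s}$ is bounded. By Lemma \ref{le:lip}(a), so is $[u]_{\al+s}$. Since $\al+s+\beta>1$, this contradicts Lemma \ref{le:crit}. Thus \eqref{holderblow} holds whenever $\al+\beta\le1$ and $T^*<\infty$.

To prove (i), suppose that $T^*<\infty$. If $\beta>\frac12$, then Lemma \ref{le:L4} contradicts Lemma \ref{le:crit} with $\ga=\frac12$. If $\ep<\beta\le\frac12$, then Lemma \ref{le:lip}(a) contradicts it with $\ga=\al$. If $\beta=\ep$, then $u$ is bounded in $C^{1-\beta}$ by Lemma \ref{le:lip}(a). We now use Silvestre's theorem \cite[Theorem 1.1 and Section 5.1]{Sil}. It states that a bounded viscosity solution of $\pp_t\theta+u\cdot\na\theta+\kappa\La^\beta\theta=0$, with $u\in L^\infty_tC^{1-\beta}_x$, is H\"older continuous for positive times. Away from $t=0$, the exponent and the bound depend only on $\beta$, $\kappa$, $\|\theta\|_{L^\infty}$ and this norm of $u$. A regular solution satisfies the equation along characteristics, so it is a viscosity solution. Hence $[\theta]_s$ is bounded on $[0,T^*)$ for some $s>0$, contrary to \eqref{holderblow}. This proves (i).

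To prove (ii), fix a smooth front profile $F$ and a radial $\chi\in C_c^\infty(\R^2)$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball. The data
\[
u_0=0,\qquad \theta_0=aF(x_1/h)\chi(x)
\]
satisfy \eqref{data} with $m=0$ and $M=1$. By Theorem \ref{shock}, they blow up when $h$ is small.

Finally, let $(u_0,\theta_0)\in\cY$, $0<a\le1$ and $\tau>0$ be arbitrary. Put
\[
m=\theta_0(0),\qquad \theta_0^h=\theta_0+aF(x_1/h)\chi .
\]
Since $\theta_0$ is bounded and Lipschitz, there is an $M$, independent of $h$, such that
\[
[u_0]_\al+\|\theta_0^h\|_{L^\infty}\le M-1,\qquad |\theta_0^h-m-aF(x_1/h)|\le aMn .
\]
Choose $h$ so small that $T_1<\min\{T_2,\tau\}$. Theorem \ref{shock} then gives $T^*<\tau$ for all data in $\cY$ within distance $a\delta_0$ of $(u_0,\theta_0^h)$ in the norm of $C^\al\times L^\infty$. The center of this ball is within distance $a$ of $(u_0,\theta_0)$. The set $\{T^*<\tau\}$ therefore has dense interior, and the proof is complete.
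\end{proof}

\end{document}
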